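\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\G}{\mathbf{G}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Cech}{\check{C}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Chb}{\overline{\mathrm{Ch}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\et}{\mathrm{et}}
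\newcommand{\MG}{\widetilde{M}(\G)}

\title[On Suslin's question and the Kneser--Tits conjecture]{On Suslin's question and the
Kneser--Tits conjecture for algebras of index $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $A$ a central simple algebra of index $p^2$ over a field $F$ of
characteristic different from $p$. We prove that the reduced Whitehead group $\SK_1(A)$ embeds in
$H^4(F,\Q_p/\Z_p(3))/[A]\cup K_2(F)$. This is the analogue for odd primes of Rost's embedding for
biquaternion algebras. It answers Suslin's question for index $p^2$: the group $\SK_1(A)$ is trivial
if $F$ has cohomological dimension at most $3$. As a corollary, the Kneser--Tits conjecture holds over
such fields for inner forms of type $\mathrm{A}$ of cube-free index, and for outer forms of odd
cube-free index, the index being prime to the characteristic.
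\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to answer a question of Suslin on the reduced Whitehead groups of
algebras of index $p^2$, and to deduce the Kneser--Tits conjecture for the corresponding groups of
type $\mathrm{A}$ over fields of cohomological dimension $3$.

Let $\G$ be an isotropic simple simply connected group over an infinite field $F$, and let $\G(F)^+$
be the subgroup generated by the $F$-points of the unipotent radicals of its parabolic $F$-subgroups.
The Kneser--Tits conjecture is the equality $\G(F)=\G(F)^+$. The quotient of these two groups is the
group $\G(F)/R$ of $R$-equivalence classes \cite[Th\'eor\`eme 7.2]{Gi}. One can study the conjecture
for a fixed Tits index over all fields, as Alsaody, Chernousov and Pianzola \cite{ACP} and Thakur
\cite{Th} did for $\mathrm{E}^{78}_{7,1}$ and $\mathrm{E}^{78}_{8,2}$. One can also fix a class of
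fields. In this direction \v{C}esnavi\v{c}ius \cite{Ce} has recently completed the proof for fields
of cohomological dimension at most $2$, while Platonov's counterexamples \cite{Pl} occur in
dimension $4$. In dimension $3$ the problem is open already for the groups $\mathbf{SL}(m,D)$, where
$D$ is a division algebra.

For these groups the quotient $\G(F)/\G(F)^+$ is the reduced Whitehead group
$$
\SK_1(D)=\mathrm{SL}(1,D)/[D^\times,D^\times].
$$
By Wang's theorem \cite{Wa} it is trivial if the index of $D$ is square-free. The first interesting
case is thus that of index $p^2$, where Platonov's examples live. In 1991 Suslin \cite{Su91} proposed
to detect $\SK_1$ by Galois cohomology of degree $4$, and asked whether it vanishes over fields of
cohomological dimension $3$. We refer to \cite{Bh} for the question in index $p^2$; it is often stated
as a conjecture for all algebras. (It is distinct from Suslin's conjecture on the generic
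non-triviality of $\SK_1$.)

For $p=2$ the answer is known. Rost embedded $\SK_1$ of a biquaternion algebra in $H^4(F,\Z/2)$, see
\cite{Me95}, and his theorem was extended to all algebras of degree $4$ by Merkurjev \cite{Me99} and
Suslin \cite{Su06}. For arbitrary index, invariants of degree $4$ were constructed by Suslin
\cite{Su91,Su06} and Kahn \cite{Kah}, and compared by Wouters \cite{Wo}. For odd $p$ none of them was
known to be injective, and the vanishing of $\SK_1$ was known only over special fields of dimension
$3$. For instance, Bhaskhar \cite{Bh} proved it for algebras of exponent $p$ over function fields of
$\ell$-adic curves, $\ell\neq p$, that contain a primitive $p^2$-th root of unity.

We prove the following.

\smallskip

\noindent
{\bf Theorem.} {\it Let $p$ be an odd prime, $F$ a field of characteristic different from $p$, and $A$
a central simple $F$-algebra of index $p^2$. Then there is an injective homomorphism
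$$
\alpha:\SK_1(A)\longrightarrow H^4(F,\Q_p/\Z_p(3))\big/\,[A]\cup K_2(F).
$$
In particular, $\SK_1(A)$ is trivial if $\cd_p(F)\leq 3$.}

\smallskip

Together with the case $p=2$, this shows that over a field of cohomological dimension $3$ every algebra
of cube-free index prime to the characteristic has trivial $\SK_1$. The consequences for the
Kneser--Tits problem are given in the last section. If the index is $p^r$ with $r\geq3$, we obtain
only that $\SK_1$ is annihilated by $p^{r-2}$ over such a field. Its vanishing remains open in that
case.

Our proof is motivic. Let $D$ be the division algebra Brauer equivalent to $A$, let $X$ be its
Severi--Brauer variety, and let $\Cech$ be the \v{C}ech simplicial scheme of $X$. The Brauer class
lifts to a class $\delta$ in the motivic cohomology of $\Cech$, from which Steenrod operations produce
two classes $b_1,b_2$. Modulo $p$, the cycles on the powers of $X$ form a complex that computes the
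cohomology of the second Frobenius kernel of $\G_a$. This cohomology ring has Krull dimension $2$, and
$b_1,b_2$ give a system of parameters for it. We deduce that in the Tate cohomology of $\Cech$, a
relation $b_2v_1=b_1v_2$ forces $v_1$ to be divisible by $b_1$. Now let $\G=\mathbf{SL}(1,D)$ and
$x\in\G(F)$. If $\alpha(x)=0$, we find such a relation on the space obtained from $\G$ by identifying
$x$ with $1$. The quotient $v_1/b_1$ turns out to be a unit multiple of the generic element of
$\SK_1$. Hence the generic element takes the same value at $x$ and at $1$.

The invariant $\alpha$ is modelled on that of \cite{Su06}; see Remark~\ref{comparison}. Working with
\v{C}ech schemes and Steenrod operations is Voevodsky's method \cite{V03b,V11}, and the use of the
generic element goes back to Suslin, Merkurjev and Kahn (compare \cite[\S10]{Kah}). The Tate
construction is that of Greenlees and May \cite{GM}. The finiteness argument of Section~\ref{periodicity}
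transfers to motives a construction of Benson and Carlson for finite groups \cite{BC}, by means of
Bondarko's weight towers \cite{Bo}.

\subsection*{Convention} Until Section~\ref{applications}, $p$ is an odd prime, $F$ is a field of
characteristic different from $p$, and $D$ is a central division $F$-algebra of degree $n=p^2$. In
particular $F$ is infinite. The group $\SK_1(D)=\SK_1(A)$ is $p$-primary, so it injects into the
corresponding group over any algebraic extension of degree prime to $p$. Passing to the perfect
closure does not change the target of $\alpha$. We therefore assume that $F$ is perfect. We write
$\Z$ for $\Z_{(p)}$, and all Chow groups and $K$-groups are localized at $p$.

\section{Preliminaries}\label{preliminaries}

This section fixes notation and collects the facts on motives that we need.

\subsection{Motivic Cohomology}
Let $\DM$ be the category of motives over $F$ with coefficients in $\Z$, with arbitrary direct sums
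and with the Tate twist inverted. Cones and colimits are taken in its usual stable enhancement. For
$B\in\DM$ we put
$$
H^{a,b}(B)=\Hom(B,\Z(b)[a]),\qquad B\{j\}=B(j)[2j].
$$
We use the following standard facts \cite{MVW}. If $Y$ is a smooth variety, then
$H^{2b,b}(Y)=\CH^b(Y)$, and $H^{a,b}(Y)=0$ when $b<0$, $a>2b$ or $a>b+\dim Y$. In weight $0$ only the
degree $0$ occurs, and in weight $1$ only the degrees $1$ and $2$. If $Y$ is projective, the dual of
$M(Y)$ is $M(Y)\{-\dim Y\}$.

By the norm residue theorem \cite[\S6]{V11}, for a smooth simplicial scheme $\Y$ the map
\begin{equation}\label{BL}
H^{a,b}(\Y)\longrightarrow H^a_{\et}(\Y,\Z(b))
\end{equation}
is bijective for $a\leq b+1$ and injective for $a=b+2$. If $F$ contains a primitive $p$-th root of
unity, viewed as a class $\tau\in H^{0,1}(F,\Z/p)$, then $H^{*,*}(F,\Z/p)=(K^M_*(F)/p)[\tau]$.

The reduction modulo $p$ of a class $c$ is written $\bar c$. We denote by
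$$
\beta:H^{a,b}(-,\Z/p)\longrightarrow H^{a+1,b}(-)
$$
the Bockstein map with \emph{integral} values. Thus $p\beta=0$, $\beta(v\bar c)=\beta(v)c$ and
$\beta(\bar cv)=(-1)^{\deg c}c\beta(v)$. The reduced powers $P^i$, of bidegree $(2i(p-1),i(p-1))$, are
stable operations on the cohomology modulo $p$ of pointed motivic spaces. They satisfy the Cartan
formula and the following rules \cite{V03a,Ri}.
\begin{enumerate}[(S1)]
\item $P^iv=v^p$ if $v\in H^{2i,i}$.
\item $P^iv=0$ if $v\in H^{a,b}$, $i>a-b$ and $i\geq b$.
\item $P^p\big(\overline{\beta P^1v}\big)=\overline{\beta P^pP^1v}$ (an Adem relation).
\end{enumerate}

\subsection{Edge Homomorphisms}
Let $\Y$ be a smooth simplicial scheme, or a simplicial object in such schemes whose terms have no
cohomology in the bidegrees $(a,b)$ with $a>2b$. For $E\in\DM$ the skeleta of $\Y$ give a spectral
sequence
$$
E_1^{k,s}=\Hom(M(\Y_k),E(w)[s])\ \Longrightarrow\ \Hom(M(\Y),E(w)[k+s]).
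$$
If its rows with $s>m$ vanish, there are edge homomorphisms
$$
e:\Hom(M(\Y),E(w)[m+k])\longrightarrow H^k(E_1^{\bullet,m}).
$$
For $E=\Z$ or $\Z/p$ we take $m=2w$, so that the top row is $\CH^w(\Y_\bullet)$ or
$\CH^w(\Y_\bullet)/p$. We shall use three properties.
\begin{enumerate}[(E1)]
\item The spectral sequence for $E$ is a module over the one for $\Z$. In particular $e$ is
multiplicative up to sign.
\item For $E=\Z/p$ the map $e$ commutes with the $P^i$, because these operations are stable.
\item Let $L^\bullet$ be a torsion-free quotient of the cosimplicial group $\CH^w(\Y_\bullet)$. The
edge maps to $H^*(L^\bullet)$ and $H^*(L^\bullet/p)$ commute with the Bockstein maps up to sign.
Indeed, both are induced by the morphism $R\Gamma(\Y_\bullet,\Z(w))\to L^\bullet[-2w]$.
\end{enumerate}

\subsection{Severi--Brauer Varieties}
Let $X$ be the Severi--Brauer variety of $D$ and $d=n-1$ its dimension. Over an algebraic closure
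$\bar F$ it is a projective space, with hyperplane class $h$. The group $\Pic(X)$ is generated by
$\varepsilon h$, where $\varepsilon$ is the exponent of $D$.

Let $h_0,\dots,h_k$ be the hyperplane classes of the factors of $X^{k+1}_{\bar F}$. The difference
$h_1-h_0$ comes from a unique class $y\in\Pic(X^2)$, and the first projection $X^2\to X$ is a
projective bundle with tautological class $y$. We write $y_i=h_i-h_{i-1}\in\Pic(X^{k+1})$. By the
projective bundle theorem, the monomials in $y_1,\dots,y_k$ with exponents at most $d$ give an
isomorphism
\begin{equation}\label{bundle}
M(X^{k+1})\simeq\bigoplus_{0\leq j_1,\dots,j_k\leq d}M(X)\{j_1+\dots+j_k\}.
\end{equation}

Let $\A\subset\DM$ be the full subcategory of finite direct sums of the motives $M(X)\{j\}$ with $j$ an
integer. Its objects are compact, and
\begin{equation}\label{orthogonal}
\Hom(B,B'[i])=0\qquad\text{for }B,B'\in\A\text{ and }i>0.
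\end{equation}
For $B\in\A$, let $\Chb{}^j(B)$ be the image of $H^{2j,j}(B)$ in $H^{2j,j}(B_{\bar F},\Z/p)$. Since
$D$ is a division algebra of $p$-power degree, a theorem of Karpenko \cite[Proposition 2.1.1]{Kar}
gives
$$
\Chb{}^j(X)=0\qquad\text{for }j>0.
$$
Hence $\Chb(B)$ is a graded $\Fp$-space with one basis vector for each summand $M(X)\{j\}$ of $B$. Since
$y_i^n=h_i^n-h_{i-1}^n=0$ modulo $p$ over $\bar F$, we get from (\ref{bundle})
$$
\Omega^k:=\Chb(X^{k+1})=\Fp[y_1,\dots,y_k]/(y_1^n,\dots,y_k^n).
$$
The cosimplicial ring $\Omega^\bullet$ is the cobar complex of the Hopf algebra $\Fp[y]/(y^{p^2})$ with
$y$ primitive. Consider the classes
$$
\eta_i=[y_1^{p^i}],\qquad
\omega_i=\Big[\tfrac1p\big((y_1+y_2)^{p^i}-y_1^{p^i}-y_2^{p^i}\big)\Big]
$$
of degrees $1$ and $2$. By \cite[I.4.27]{Ja},
\begin{equation}\label{cobar}
H^*(\Omega^\bullet)=\Lambda(\eta_0,\eta_1)\otimes\Fp[\omega_1,\omega_2].
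\end{equation}
Likewise, the cobar complex of $\Fp[y]$ has cohomology
$\Lambda(\eta_0,\eta_1,\dots)\otimes\Fp[\omega_1,\omega_2,\dots]$.

\begin{lemma}\label{local}
The category $\A$ is closed under direct summands. If $f:B'\to B$ is a morphism in $\A$ and
$f^*:\Chb(B)\to\Chb(B')$ is injective, then $f$ is a split epimorphism.
\end{lemma}

\begin{proof}
Let $\varphi$ be an endomorphism of $M(X)$. Over $\bar F$ and modulo $p$ it is a multiple of
$y^d=\sum h_0^ih_1^{d-i}$, which is the class of the diagonal. If this multiple is nonzero, then
$\varphi_{\bar F}$ is invertible, and so is $\varphi$ by the nilpotence theorem
\cite[Theorem 8.2]{CGM}. Thus $M(X)$ has a local endomorphism ring, whose maximal ideal consists of
the elements acting by zero on $\Chb(X)$. The motives $M(X)\{j\}$ are pairwise non-isomorphic. Hence
$\A$ is a Krull--Schmidt category, and a morphism inducing zero on $\Chb$ lies in its radical.

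Every graded linear map $\Chb(B')\to\Chb(B)$ is induced by a morphism, given by a matrix of integers.
So there is $s:B\to B'$ such that $fs$ induces the identity on $\Chb(B)$. Then $fs$ is invertible.
\end{proof}

\subsection{The \v{C}ech Motive}
Let $\Cech$ be the simplicial scheme with $\Cech_k=X^{k+1}$. Let $\X$ be its motive and
$\widetilde\X$ the cone of $\X\to\Z$. Then
$$
M(X)\otimes\widetilde\X=0,\qquad H^*_{\et}(\Cech,\Z(b))=H^*_{\et}(F,\Z(b)),
$$
see \cite{V03b}. The first equality and duality imply that $\X\otimes\X=\X$ and
$$
\Hom(B\otimes\X,B'\otimes\X)=\Hom(B\otimes\X,B')
$$
for all $B,B'$. In particular a class $c\in H^{a,b}(\X)$ is a morphism $\X\to\X(b)[a]$.

The $i$-th degeneracy map sends $y_i$ to $0$. So by (\ref{bundle}), $\X$ is the colimit of its skeleta
$\X_k$, where $\X_0=M(X)$ and
\begin{equation}\label{cells}
\X_k/\X_{k-1}\simeq\bigoplus_{1\leq j_1,\dots,j_k\leq d}M(X)\{j_1+\dots+j_k\}[k].
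\end{equation}
We call these summands the \emph{$k$-cells} of $\X$. A $k$-cell has twist at least $k$, so only finitely
many cells contribute to the cohomology of a given weight.

\section{The Brauer Class and Its Steenrod Powers}

In this section we describe the cohomology of $\X$ in low weights and introduce the classes $b_1$ and
$b_2$.

\subsection{Cohomology in Low Weights}

\begin{lemma}\label{low}
\begin{enumerate}[\rm(i)]
\item There is a unique $\delta\in H^{3,1}(\X)$ with $e(\delta)=[y]$. It restricts to zero on $X$, and
its image in $\mathrm{Br}(F)$ generates the same subgroup as $[D]$.
\item $H^{2,2}(\X)=K_2(F)$ and $H^{3,2}(\X)=0$.
\item $H^{5,3}(\X)/\delta K_2(F)$ embeds in $H^4(F,\Q_p/\Z_p(3))/[D]\cup K_2(F)$.
\item The restriction map $H^{5,3}(\X)/\delta K_2(F)\to H^{5,3}(X)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{cells}), $H^{3,1}(\X)$ is the quotient of $\Z y$ by the coboundary of $\Pic(X)$. It is
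therefore cyclic of order $\varepsilon$. By (\ref{BL}) it embeds in $\mathrm{Br}(F)$. As
$H^{3,1}(X)=0$, its image lies in the kernel of $\mathrm{Br}(F)\to\mathrm{Br}(F(X))$, which is
generated by $[D]$. This proves (i). Assertions (ii) and (iii) follow from (\ref{BL}), since
$H^5_{\et}(F,\Z(3))=H^4(F,\Q_p/\Z_p(3))$.

A $k$-cell of twist $j\geq k\geq1$ contributes $H^{5-k-2j,3-j}(X)$ to $H^{5,3}(\X)$. This group is
zero unless $k=j=1$. So a class vanishing on $X$ is determined by a cochain $cy$ with
$c\in H^{2,2}(X)$. The map $H^{2,2}(\X)\to H^{2,2}(X)$ is onto, because $H^{3,2}(\X/\X_0)=0$ by
(\ref{cells}). Thus $c$ comes from $K_2(F)$, and by (E1) our class is $\pm\delta c$.
\end{proof}

\subsection{The Classes $b_1$ and $b_2$}
Put
$$
\delta_0=\bar\delta,\qquad\delta_i=P^{p^{i-1}}\delta_{i-1},\qquad
b_i=\beta(\delta_i)\in H^{2p^i+2,p^i}(\X)\quad(i\geq1).
$$
By (S3) we have $\bar b_2=P^p\bar b_1$.

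\begin{lemma}\label{edgeb}
For $i=1,2$ the image of $e(b_i)$ in $H^2(\Omega^\bullet)$ is $\pm\omega_i$.
\end{lemma}

\begin{proof}
By (E2) and (S1), $e(\delta_i)=[y^{p^i}]$. The integral cochain $y^{p^i}$ has coboundary
$y_1^{p^i}+y_2^{p^i}-(y_1+y_2)^{p^i}$. Now apply (E3), taking for $L^\bullet$ the image of
$\CH(X^{\bullet+1})$ in $\CH(X^{\bullet+1}_{\bar F})$.
\end{proof}

We need two instability relations that are not covered by (S1) and (S2). Relations of this kind are
studied in general in \cite{GW}; we include a proof of the ones we use.

\begin{lemma}\label{unstable}
Assume that $F$ contains a primitive $p$-th root of unity. Then $P^i\bar\delta=0$ for $i\geq2$, and
$P^{p+1}\bar b_1=\tau^{p-1}\bar b_1^{\,p}$.
\end{lemma}

\begin{proof}
Since $H^{3,1}$ is the second cohomology of $\G_m$, the class $\delta$ is the pull-back of the
tautological class on the simplicial sheaf $\mathcal K=K(\G_m,2)=B(B\G_m)$. So it suffices to treat
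the tautological class, for which we keep the notation $\delta,\delta_i,b_i$.

Consider the spectral sequence of the simplicial object $[k]\mapsto(B\G_m)^k$ with coefficients in
$\Z/p$. Its $E_1$-term is the tensor product of $H^{*,*}(F,\Z/p)$ with the cobar complex of $\Fp[y]$.
It converges, since the normalized cochains of degree $k$ have weight at least $k$. The $E_2$-term is
$$
H^{*,*}(F,\Z/p)\otimes\Lambda(\eta_0,\eta_1,\dots)\otimes\Fp[\omega_1,\omega_2,\dots].
$$
As in Lemma~\ref{edgeb}, $\eta_i=e(\delta_i)$ and $\omega_i=\pm e(\bar b_i)$. So the spectral sequence
degenerates, and $H^{*,*}(\mathcal K,\Z/p)$ is a free $H^{*,*}(F,\Z/p)$-module. In particular
multiplication by $\tau$ is injective on it.

By (S2) and the Cartan formula, the $P^i$ commute with multiplication by $\tau$. As $\tau\bar\delta$
has bidegree $(3,2)$, (S2) gives $\tau P^i\bar\delta=0$ for $i\geq2$. As $\tau\bar b_1$ has bidegree
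$(2p+2,p+1)$, (S1) gives $\tau P^{p+1}\bar b_1=\tau^p\bar b_1^{\,p}$. It remains to cancel $\tau$.
\end{proof}

\section{Periodicity in Tate Cohomology}\label{periodicity}

We now show that $b_1$ and $b_2$ behave like a regular sequence in the Tate cohomology of $\Cech$. This
is the step that requires the degree of $D$ to be at most $p^2$.

\subsection{A Finiteness Criterion}
A \emph{tower} on $N\in\DM$ is a sequence $\dots\to N_{k-1}\to N_k\to\dots$ with colimit $N$, such that
$N_k=0$ for $k\ll0$ and $N_k/N_{k-1}\simeq C_k[k]$ with $C_k\in\A$. By (\ref{cells}), all twists and
shifts of $\X$ have towers.

\begin{lemma}\label{cones}
If $N$ and $N'$ have towers, then so does the cone of any morphism $N\to N'$.
\end{lemma}

\begin{proof}
By (\ref{orthogonal}) and compactness, $\Hom(C_k[k],N'/N'_k)=0$. So the morphism can be lifted step by
step to a morphism of towers. The cones of the maps $N_{k-1}\to N'_k$ then form a tower. Its
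subquotients are $(C'_k\oplus C_{k-1})[k]$, again by (\ref{orthogonal}).
\end{proof}

Next we extend $\Chb$ to a cohomology theory on $\DM$. Starting with the motive $\Z$, form the cone of
the sum of all morphisms $M(X)\{j\}\to\Z$ that vanish modulo $p$ over $\bar F$. Then, for $k=1,2,\dots$
in turn, form the cone of the sum of all morphisms from the motives $M(X)\{j\}[k]$ to the object already
constructed. Let $\mathfrak k$ be the colimit. By (\ref{orthogonal}) and compactness, the morphism
$\Z\to\mathfrak k$ induces for every $B\in\A$ an isomorphism
$$
\Hom(B,\mathfrak k\{j\})=\Chb{}^j(B),
$$
and $\Hom(B,\mathfrak k\{j\}[k])=0$ for $k\neq0$. For $N\in\DM$ set
$$
\mathcal H^k(N)=\bigoplus_j\Hom(N,\mathfrak k\{j\}[k]).
$$
This is a cohomological functor. If $N$ has a tower, then $\mathcal H^*(N)$ is the cohomology of the
complex $\Chb(C_\bullet)$. The spectral sequence of $\Cech$ with coefficients in $\mathfrak k$ has a
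single row, so
\begin{equation}\label{HX}
\mathcal H^*(\X)=H^*(\Omega^\bullet).
\end{equation}
By (E1) and Lemma~\ref{edgeb}, the class $b_i$ acts on this group as multiplication by $\pm\omega_i$.

\begin{proposition}\label{finite}
Assume that $N$ has a tower and that $\mathcal H^k(N)=0$ for $k\gg0$. Then $N$ lies in the triangulated
subcategory generated by $\A$.
\end{proposition}

\begin{proof}
Suppose that the tower starts in degree $k$, so that $N_k=C_k[k]$. Let $f:C_{k+1}\to C_k$ be the
attaching map. Then $\mathcal H^k(N)$ is the kernel of $f^*$ on $\Chb(C_k)$. We can choose a sum $B$
of some of the summands $M(X)\{j\}$ of $C_k$ so that this kernel maps isomorphically onto $\Chb(B)$.

Let $N'$ be the cone of $B[k]\to N$. Then $\mathcal H^i(N')=0$ for $i\leq k$, and
$\mathcal H^i(N')=\mathcal H^i(N)$ for $i>k$. The object $N'$ has a tower with first terms $C_k/B$
and $C_{k+1}$, and its attaching map $C_{k+1}\to C_k/B$ is injective on $\Chb$. By Lemma~\ref{local}
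this map is a split epimorphism with kernel in $\A$. Hence $N'$ has a tower starting in degree $k+1$.

After finitely many such steps we reach an object $N''$ with $\mathcal H^*(N'')=0$. From then on $B=0$,
so $N''$ has towers starting in arbitrarily high degree. By (\ref{orthogonal}), $\Hom(C[i],N'')=0$ for
all $C\in\A$ and all $i$. Since $N''$ is built from the objects $C[i]$ by cones and colimits, $N''=0$.
\end{proof}

\subsection{Tate Cohomology}
For $N\in\DM$ with $N\otimes\widetilde\X=0$ put
$$
t(N)=\widetilde\X\otimes\iHom(\X,N),\qquad\widehat H^{a,b}(B;N)=\Hom(B,t(N)(b)[a]).
$$
We write $\widehat H^{a,b}(B)$ for $\widehat H^{a,b}(B;\X)$. The functor $t$ is exact. A class of
$H^{*,*}(\X)$ acts naturally on every such $N=N\otimes\X$, and hence on these groups.

Since $M(X)$ is dualizable and $M(X)\otimes\widetilde\X=0$, we have
$$
\iHom(\widetilde\X,M(X))=0,\qquad M(X)\otimes\iHom(\widetilde\X,\Z)=0.
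$$
The first equality gives $t(M(X))=\widetilde\X\otimes M(X)=0$. The second gives
$\X\otimes\iHom(\X,\X)=\X\otimes\iHom(\X,\Z)=\X$. We thus have a triangle
$\X\to\iHom(\X,\X)\to t(\X)$ and, for every $B$, an $H^{*,*}(\X)$-linear long exact sequence
\begin{equation}\label{Tate}
\Hom(B,\X(b)[a])\to H^{a,b}(B\otimes\X)\to\widehat H^{a,b}(B)\xrightarrow{\ \partial\ }
\Hom(B,\X(b)[a+1]).
\end{equation}

\begin{theorem}\label{Koszul}
Let $B\in\DM$ and $v\in\widehat H^{a,b}(B)$. If $b_2v$ is divisible by $b_1$, then so is $v$.
\end{theorem}

\begin{proof}
Let $N$ be the cone of $b_1:\X\to\X(p)[2p+2]$, and let $N'$ be the cone of $b_2:N\to N(p^2)[2p^2+2]$.
By Lemma~\ref{cones}, $N'$ has a tower. By (\ref{cobar}) and (\ref{HX}), $b_1$ acts injectively on
$\mathcal H^*(\X)$. So, up to a shift,
$$
\mathcal H^*(N)=\Lambda(\eta_0,\eta_1)\otimes\Fp[\omega_2],
$$
with $b_2$ acting as $\pm\omega_2$. It follows that $\mathcal H^*(N')$ has dimension $4$. By
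Proposition~\ref{finite}, $N'$ lies in the triangulated subcategory generated by $\A$, whence
$t(N')=0$. Therefore $b_2$ acts bijectively on $\widehat H^{*,*}(B;N)$. The triangle defining $N$
embeds $\widehat H^{*,*}(B)/b_1\widehat H^{*,*}(B)$ in this group, compatibly with $b_2$. The theorem
follows.
\end{proof}

\section{The Group $\mathbf{SL}(1,D)$}

From now on $\G=\mathbf{SL}(1,D)$. We write $\MG$ for the cone of the unit section $\Z\to M(\G)$, and
$\widetilde H^{a,b}(\G\times S)=H^{a,b}(\MG\otimes M(S))$. A point $x\in\G(F)$ defines a morphism
$x:\Z\to\MG$.

\subsection{The Eigenvalue Class}
Let
$$
\mathcal E=\{(g,z)\in\G\times X\ |\ gz=z\}.
$$
This is a smooth closed subvariety of codimension $d$. Over $\bar F$ its points are the pairs
consisting of a matrix and an eigenline, and the eigenvalue is an invertible function $\lambda$ on
$\mathcal E$ defined over $F$. Pushing $\lambda\in H^{1,1}(\mathcal E)$ forward, we obtain
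$$
\Theta\in H^{2d+1,d+1}(\G\times X).
$$
For $S$ smooth and $f\in\CH^j(X\times S)$, let $\Theta(f)\in H^{2j+1,j+1}(\G\times S)$ be the
push-forward of $\Theta\cdot f$ along $X$. This construction is natural in $S$ and $\CH(S)$-linear.

Pull-backs of $\Theta$ are computed by the excess intersection formula \cite{De}. Let $T\to\G$ be a
morphism with $T$ and $T\times_\G\mathcal E$ smooth. Then the pull-back of $\Theta$ is a sum over the
components $Z$ of $T\times_\G\mathcal E$. The term for $Z$ is the push-forward of the product of
$\lambda|_Z$ with the Euler class of the excess bundle. So a component of codimension $d$ in $T\times X$
contributes the push-forward of $\lambda|_Z$, and a component on which $\lambda=1$ contributes nothing.
In particular $\Theta$ vanishes on the unit section. By duality it defines a morphism
$$
\theta:\MG\longrightarrow M(X)(1)[1],
$$
and $\Theta(f)$ is the composite of $\theta$ with the correspondence $f$.

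\begin{proposition}\label{structure}
Let $S$ be a smooth variety with a morphism to $X$, and let $w\in\Pic(X\times S)$ have degree $1$ on the
fibres over $S$. Then $H^{*,*}(\G\times S)$ is a free $H^{*,*}(S)$-module with basis
$$
\Theta(w^{j_1})\cdots\Theta(w^{j_k}),\qquad 1\leq j_1<\dots<j_k\leq d,\quad k\geq0.
$$
Consequently:
\begin{enumerate}[\rm(i)]
\item $\widetilde H^{a,b}(\G\times S)=0$ if $a\geq2b$ or $b\leq1$;
\item $\Theta$ induces isomorphisms
$$
\CH^j(X\times S)/\CH^j(S)\simeq\widetilde H^{2j+1,j+1}(\G\times S).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
There is a vector bundle $V$ on $S$ with $X\times S=\mathbb P(V)$ and $\G\times S=\mathbf{SL}(V)$.
The motive of $\mathbf{SL}_n$ is a sum of Tate motives. Its cohomology has a basis over $H^{*,*}(F)$
formed by the products of distinct classes $\rho_j$ of bidegree $(2j+1,j+1)$, where $1\leq j\leq d$
\cite{Pu,Wi}. In particular $\widetilde H^{1,1}=0$, so that $\Theta(1)=0$ in the split case. Changing
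$w$ by an element of $\Pic(S)$ therefore changes the $\Theta(w^j)$ by a unitriangular transformation.
By Mayer--Vietoris, it suffices to show that in the split case $\Theta(h^j)$ generates the group
$\widetilde H^{2j+1,j+1}(\mathbf{SL}_n)=\Z\rho_j$. In other words, we must show that it is not divisible
by $p$.

Let $\mathcal V$ be the variety of decompositions $F^n=\ell\oplus\ell'\oplus W$ with $\ell,\ell'$
lines. It is an affine bundle over the complement of the diagonal in $\mathbb P^d\times\mathbb P^d$.
Consider the morphism
$$
(\G_m\setminus\{\pm1\})\times\mathcal V\longrightarrow\mathbf{SL}_n
$$
given by the matrix with eigenvalues $u,u^{-1},1$ on $\ell,\ell',W$. By the rule above, $\Theta(h^j)$
pulls back to $\{u\}(h_0^j-h_1^j)$, which has residue $h_0^j-h_1^j$ at $u=0$. In degrees at most $d$ the
only relation between $h_0$ and $h_1$ in $\CH(\mathcal V)$ is $\sum h_0^ih_1^{d-i}=0$. So the residue
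is nonzero modulo $p$ for $1\leq j\leq d$.

A product of $k$ of the generators has bidegree $(2m-k,m)$ with $m\geq2k$. This gives (i) and (ii).
\end{proof}

We recall a theorem of Merkurjev and Suslin \cite{MS}. The group $H^{2d+1,d+1}(X)$ is generated by the
pairs $(z,c)$, where $z$ is a closed point and $c\in F(z)^\times=K_1(D_{F(z)})$. Sending $(z,c)$ to the
transfer of $c$ gives an isomorphism
$$
H^{2d+1,d+1}(X)=\Hom(\Z,M(X)(1)[1])\simeq K_1(D).
$$

\begin{lemma}\label{value}
For $x\in\G(F)$, this isomorphism takes $x^*\Theta$ to the class $[x]\in K_1(D)$.
\end{lemma}

\begin{proof}
If $L=F[x]$ is a maximal subfield of $D$, then the fibre of $\mathcal E$ over $x$ is
$\mathrm{Spec}\,L$, with $\lambda=x$. The transfer of $x\in L^\times$ is $[x]$. Since $\G$ is
unirational, every element of $\G(F)$ is a product of two elements of this kind. So it remains to see
that $x^*\Theta$ is additive in $x$. By Proposition~\ref{structure}, applied with $S=\G\times X$ and
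with $S=X$, a class in $H^{2d+1,d+1}(\G\times\G\times X)$ is determined by its restrictions to
$\G\times1\times X$ and $1\times\G\times X$. Hence the pull-back of $\Theta$ under multiplication is the
sum of its pull-backs under the two projections.
\end{proof}

\subsection{The Generic Element}
Let $\xi:\MG\to\X(1)[1]$ be the composite of $\theta$ with the map induced by $M(X)\to\X$.

\begin{proposition}\label{generic}
\begin{enumerate}[\rm(i)]
\item $\Hom(\Z,\X(1)[1])\simeq K_1(D)$, and $\xi\circ x$ corresponds to $[x]$ for every $x\in\G(F)$.
\item $\Hom(\MG,\X(1)[1])$ is generated by $\xi$.
\item $\Hom(\MG,\X\{b\})=0$ for all $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
The motives $\Z$ and $\MG$ are compact, so we may argue cell by cell. For a $k$-cell of twist $j$ with
$k\geq1$, and for $i=0,1$, we have
$$
\Hom(\Z,M(X)\{j\}(1)[k+i])=H^{2(d+j)+k+i,\,d+j+1}(X)=0,
$$
since the degree exceeds the weight by more than $d$. So
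$\Hom(\Z,\X(1)[1])=\Hom(\Z,M(X)(1)[1])$, and (i) follows from Lemma~\ref{value}.

Next,
$$
\Hom(\MG,M(X)\{j\}(b)[k+a])=\widetilde H^{2(d+j)+k+a,\,d+j+b}(\G\times X),
$$
which vanishes for $k+a\geq2b$ by Proposition~\ref{structure}(i). This gives (iii). It also shows that
every morphism $\MG\to\X(1)[1]$ factors through $M(X)(1)[1]$. By Proposition~\ref{structure}(ii), a
morphism $\MG\to M(X)(1)[1]$ is the composite of $\theta$ with an endomorphism of $M(X)$. As
$\Hom(M(X),\X)=H^{0,0}(X)=\Z$, assertion (ii) follows.
\end{proof}

\subsection{The Class of Degree Three}
Define the cosimplicial group $\mathcal M^\bullet$ by the exact sequence
\begin{equation}\label{Mseq}
0\longrightarrow\CH(X^{\bullet+1})\longrightarrow\CH(X\times X^{\bullet+1})\longrightarrow
\mathcal M^\bullet\longrightarrow0.
\end{equation}
By Proposition~\ref{structure}, $\mathcal M^\bullet$ is the top row of the spectral sequence converging
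to $H^{*,*}(\MG\otimes\X)$. We thus have edge maps
$$
e:H^{2b-1+k,b}(\MG\otimes\X)\longrightarrow H^k(\mathcal M^\bullet).
$$
Let $h'$ be the hyperplane class of the extra factor $X$, and let $w=h'-h_0\in\Pic(X\times X)$. The
coboundary of $w$ is $-y$.

By Proposition~\ref{structure}(i), the cells of $\X$ of twist $j$ do not contribute to
$H^{*,b}(\MG\otimes\X)$ when $b-j\leq1$. Hence
\begin{equation}\label{weightone}
H^{*,1}(\MG\otimes\X)=0,
\end{equation}
and there is a unique class $\rho\in H^{3,2}(\MG\otimes\X)$ that restricts to $\Theta(w)$ on
$\G\times X$.

\begin{lemma}\label{rho}
We have $\delta\rho=0$ and $b_1\rho\neq0$.
\end{lemma}

\begin{proof}
The $k$-cells with $k\geq2$ do not contribute in weight $3$, so the edge map
$H^{6,3}(\MG\otimes\X)\to H^1(\mathcal M^\bullet)$ is injective. It takes $\delta\rho$ to $\pm[yw]$.
The coboundary of $w^2$ is $(w-y)^2-w^2$, which equals $-2yw$ in $\mathcal M^1$. Since $p$ is odd,
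$\delta\rho=0$.

By (E1), $e(b_1\rho)=\pm e(b_1)\cup[w]$. The connecting homomorphism of (\ref{Mseq}) takes this class
to $\pm e(b_1)\cup[y]$. By Lemma~\ref{edgeb} its image in $H^3(\Omega^\bullet)$ is
$\pm\omega_1\eta_0$, which is nonzero by (\ref{cobar}).
\end{proof}

\subsection{The Invariant}
Define $M_\delta$ by the triangle
$$
\X\{1\}\longrightarrow M_\delta\longrightarrow\X\xrightarrow{\ \delta\ }\X(1)[3].
$$
For every $B\in\DM$ it gives an exact sequence
\begin{multline}\label{Mdelta}
H^{2,2}(B\otimes\X)\xrightarrow{\ \delta\ }H^{5,3}(B\otimes\X)\longrightarrow H^{5,3}(B\otimes M_\delta)\\
\longrightarrow H^{3,2}(B\otimes\X)\xrightarrow{\ \delta\ }H^{6,3}(B\otimes\X).
\end{multline}
For $B=\Z$, Lemma~\ref{low}(ii) shows that $H^{5,3}(M_\delta)=H^{5,3}(\X)/\delta K_2(F)$. For $B=\MG$,
Lemma~\ref{rho} shows that $\rho$ lifts to a class $\sigma\in H^{5,3}(\MG\otimes M_\delta)$. We fix such
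a lift and put, for $x\in\G(F)$,
$$
\alpha(x)=x^*\sigma\in H^{5,3}(\X)/\delta K_2(F).
$$
By Lemma~\ref{low}(iii), this group embeds in $H^4(F,\Q_p/\Z_p(3))/[D]\cup K_2(F)$.

\begin{proposition}\label{homomorphism}
The map $\alpha$ is a homomorphism, and it factors through $\SK_1(D)$.
\end{proposition}

\begin{proof}
Since $\delta$ vanishes on $X$, the map $M(X)\to\X$ lifts to $M_\delta$. By
Proposition~\ref{structure}(ii), the pull-back of $\sigma$ to $\G\times X$ is $\Theta(f)$ for some
$f\in\CH^2(X\times X)$. So the restriction of $\alpha(x)$ to $X$ is the image of $x^*\Theta$ under the
correspondence $f$. By Lemma~\ref{value}, it is an additive function of $[x]\in K_1(D)$. We conclude by
Lemma~\ref{low}(iv).
\end{proof}

\section{The End of the Proof}

It remains to show that $\alpha$ is injective. For $x\in\G(F)$ with $x\neq1$, let $B_x$ be the cone of
$x:\Z\to\MG$. This is the reduced motive of the pointed space $\G/\{1,x\}$. Thus
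$H^{*,*}(B_x\otimes\X)$ is the reduced cohomology of the pointed space $(\G/\{1,x\})\wedge\Cech_+$, and
the rules (S1)--(S3) apply to it.

\begin{proposition}\label{relation}
Assume that $F$ contains a primitive $p$-th root of unity. Let $u\in H^{3,2}(B_x\otimes\X)$ satisfy
$\delta u=0$, and put $v_1=\beta P^1\bar u\in H^{2p+2,p+1}(B_x\otimes\X)$. Then
$$
b_1u=\delta v_1,
$$
and $b_2v_1$ is divisible by $b_1$.
\end{proposition}

\begin{proof}
Let $s=P^1\bar u$ and $v_2=\beta P^ps$. By (S3) we have $\bar v_2=P^p\bar v_1$, and by (S2) we have
$P^i\bar u=0$ for $i\geq2$.

Applying $P^1$ to $\bar\delta\bar u=0$ gives $\delta_1\bar u+\bar\delta s=0$. Applying $\beta$ to this
equation gives $b_1u=\delta v_1$.

Now reduce the last equation modulo $p$ and apply $P^{p+1}$. By the Cartan formula, (S1) and
Lemma~\ref{unstable}, the result is
$$
\tau^{p-1}\bar b_1^{\,p}\bar u+\bar b_2s=\bar\delta\bar v_1^{\,p}+\delta_1\bar v_2.
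$$
Apply $\beta$ once more. The first term on the right is the reduction of an integral class, so it
disappears. We obtain
$$
\beta(\tau^{p-1})\,b_1^pu+b_2v_1=b_1v_2,
$$
which proves the second assertion.
\end{proof}

The theorem of the introduction is a consequence of the next statement.

\begin{theorem}\label{main}
The homomorphism $\alpha:\SK_1(D)\to H^{5,3}(\X)/\delta K_2(F)$ is injective.
\end{theorem}

\begin{proof}
Let $x\in\G(F)$, $x\neq1$, satisfy $\alpha(x)=0$. The classes $\delta$, $\rho$ and $\sigma$ can be
pulled back to $F(\mu_p)$, whose degree over $F$ is prime to $p$. So we may assume that $F$ contains a
primitive $p$-th root of unity.

Since $x^*\sigma=0$, the class $\sigma$ lifts to $H^{5,3}(B_x\otimes M_\delta)$. By (\ref{Mdelta}), the
image of this lift in $H^{3,2}(B_x\otimes\X)$ is a class $u$ with $\delta u=0$ that restricts to $\rho$
on $\MG\otimes\X$. Let $v_1$ be as in Proposition~\ref{relation}. By that proposition and
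Theorem~\ref{Koszul}, there is
$$
\zeta\in\widehat H^{0,1}(B_x)
$$
such that $b_1\zeta$ is the image of $v_1$ in $\widehat H^{2p+2,p+1}(B_x)$.

Let $\zeta'$ and $v_1'$ be the restrictions of $\zeta$ and $v_1$ along $\MG\to B_x$. By (\ref{Tate}) and
(\ref{weightone}), the map
$$
\partial:\widehat H^{0,1}(\MG)\longrightarrow\Hom(\MG,\X(1)[1])
$$
is bijective. By Proposition~\ref{generic}(ii), $\partial\zeta'=m\xi$ for some $m\in\Z$. The morphism
$\partial\zeta'$ factors through $B_x$, so its composite with $x$ is zero. By
Proposition~\ref{generic}(i), this means that
$$
m[x]=0\quad\text{in }K_1(D).
$$

It remains to show that $m$ is prime to $p$. Suppose that it is not. Then $\zeta'$ is divisible by
$p$, and $b_1\zeta'=0$ because $pb_1=0$. So $v_1'$ maps to zero in $\widehat H^{2p+2,p+1}(\MG)$. By
(\ref{Tate}) and Proposition~\ref{generic}(iii), $v_1'=0$. Restricting the equation $b_1u=\delta v_1$ to
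$\MG\otimes\X$, we get $b_1\rho=0$. This contradicts Lemma~\ref{rho}.

Thus $m$ is a unit. As $\SK_1(D)$ is $p$-primary, the class of $x$ in it is trivial.
\end{proof}

\begin{remark}\label{comparison}
By Proposition~\ref{structure}, every class in $\widetilde H^{5,3}(\G\times X)$ has the form
$c\,\Theta(w^2)+l\,\Theta(w)$ with $c\in\Z$ and $l\in\Pic(X)$. The second term vanishes at every
$x\in\G(F)$, because $x^*\rho\in H^{3,2}(\X)=0$. So the restriction of $\alpha(x)$ to $X$ is
$c\,x^*\Theta(w^2)$ for a constant $c$. By Theorem~\ref{main}, $c$ is a unit unless $\SK_1(D)$ is
trivial. Up to a unit, $\alpha$ therefore does not depend on the choice of $\sigma$. It is obtained by
evaluating at $x$ any class of $\widetilde H^{5,3}(\G\times X)$ that generates
$\widetilde H^{5,3}(\mathbf{SL}_n)$ on the fibres over $X$, such as the third Chern class of the
tautological automorphism. Compare the construction of \cite{Su06}.
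\end{remark}

\section{Applications}\label{applications}

In this section $F$ is an arbitrary infinite field and the primes are not assumed to be odd.

\subsection{Fields of Cohomological Dimension Three}

\begin{theorem}\label{cd3}
Let $A$ be a central simple $F$-algebra of index $\prod p^{r_p}$. Assume that every prime $p$ with
$r_p\geq2$ is different from the characteristic of $F$ and satisfies $\cd_p(F)\leq3$. Then $\SK_1(A)$
is annihilated by
$$
\prod_{r_p\geq2}p^{r_p-2}.
$$
In particular, $\SK_1(A)$ is trivial if the index of $A$ is cube-free.
\end{theorem}

\begin{proof}
The group $\SK_1(A)$ is the direct sum of the groups attached to the primary components of $A$. So we
may assume that $A$ is a division algebra of degree $p^r$. For $r\leq1$ we have Wang's theorem. For
$r=2$ and $p$ odd we apply Theorem~\ref{main}. For $r=2$ and $p=2$, the group $\SK_1(A)$ embeds in a
quotient of $H^4(F,\mu_4^{\otimes3})=0$ by \cite{Su06}.

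Let $r>2$, and let $L\subset A$ be a maximal subfield separable over $F$. Let $F'$ be the fixed field
of a Sylow $p$-subgroup of the Galois group of the normal closure of $L$. The extension $LF'/F'$ has
degree $p^r$ and contains a subextension $E/F'$ of degree $p^{r-2}$. Then $A_E$ has index $p^2$, so
$\SK_1(A_E)$ is trivial. By restriction and transfer, $\SK_1(A)$ is annihilated by $[E:F]$, and hence
by $p^{r-2}$.
\end{proof}

The theorem applies, for example, to function fields of complex threefolds, and to algebras of odd
index over function fields of curves over number fields. By Platonov's examples, the bound on the
cohomological dimension cannot be improved.

\subsection{The Kneser--Tits Problem in Type $\mathrm{A}$}

\begin{theorem}
Let $F$ have cohomological dimension at most $3$, and let $\G$ be one of the following groups:
\begin{enumerate}[\rm(i)]
\item $\mathbf{SL}(1,A)$, where $A$ has cube-free index;
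\item $\mathbf{SU}(A,\iota)$, where $\iota$ is an involution of the second kind and $A$ has odd
cube-free index.
\end{enumerate}
Assume that the index of $A$ is prime to the characteristic of $F$. Then $\G(F)/R$ is trivial. If $\G$
is isotropic, then the Kneser--Tits conjecture holds for $\G$.
\end{theorem}

\begin{proof}
In case (i) we have $\G(F)/R\simeq\SK_1(A)$ by \cite{Vos}, and Theorem~\ref{cd3} applies.

In case (ii), let $D$ be the division algebra Brauer equivalent to $A$, let $m$ be its degree, and equip
it with an involution of the second kind, again denoted by $\iota$. By \cite{CM},
$\G(F)/R\simeq\Sigma'/\Sigma$. Here $\Sigma'\subset D^\times$ consists of the elements with reduced norm
in $F$, and $\Sigma$ is generated by the symmetric elements. The group $\Sigma$ contains
$[D^\times,D^\times]$ \cite[\S17]{KMRT}, which equals $\mathrm{SL}(1,D)$ by Theorem~\ref{cd3}. Let
$a\in\Sigma'$. The elements $a\iota(a)$ and $\Nrd(a)$ are symmetric, while $a\iota(a)^{-1}$ and
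$a^m\Nrd(a)^{-1}$ have reduced norm $1$. Hence $a^2$ and $a^m$ lie in $\Sigma$. Since $m$ is odd, so
does $a$.

The last assertion follows from \cite[Th\'eor\`eme 7.2]{Gi}.
\end{proof}

\subsection{Function Fields of $\ell$-adic Curves}
We conclude with an extension of the main result of \cite{Bh}. It needs no roots of unity, and the
exponent may be divisible by the residue characteristic.

\begin{corollary}
Let $F$ be the function field of a curve over a finite extension of $\Q_\ell$. Then $\SK_1(A)$ is
trivial for every central simple $F$-algebra $A$ of square-free exponent.
\end{corollary}

\begin{proof}
The field $F$ has characteristic $0$ and cohomological dimension $3$. By \cite{Sa} and \cite{PS}, the
index of $A$ divides the square of its exponent, so it is cube-free. Now apply Theorem~\ref{cd3}.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[ACP]{ACP} S.\ Alsaody, V.\ Chernousov and A.\ Pianzola, \emph{On the Tits--Weiss conjecture
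and the Kneser--Tits conjecture for $\mathrm{E}^{78}_{7,1}$ and $\mathrm{E}^{78}_{8,2}$} (with an
appendix by R.\ M.\ Weiss), Forum Math.\ Sigma \textbf{9} (2021), e75.

\bibitem[BC]{BC} D.\ Benson and J.\ Carlson, \emph{Projective resolutions and Poincar\'e duality
complexes}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{342} (1994), 447--488.

\bibitem[Bh]{Bh} N.\ Bhaskhar, \emph{Reduced Whitehead groups of prime exponent algebras over $p$-adic
curves}, arXiv:1808.09021.

\bibitem[Bo]{Bo} M.\ Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral
sequences, and complexes (for motives and in general)}, J.\ K-Theory \textbf{6} (2010), 387--504.

\bibitem[Ce]{Ce} K.\ \v{C}esnavi\v{c}ius, \emph{Kneser--Tits over fields of cohomological dimension
$\leq2$} (with an appendix by A.\ Bouthier and F.\ Scavia), arXiv:2611.27803.

\bibitem[CGM]{CGM} V.\ Chernousov, S.\ Gille and A.\ Merkurjev, \emph{Motivic decomposition of isotropic
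projective homogeneous varieties}, Duke Math.\ J.\ \textbf{126} (2005), 137--159.

\bibitem[CM]{CM} V.\ Chernousov and A.\ Merkurjev, \emph{$R$-equivalence and special unitary groups},
J.\ Algebra \textbf{209} (1998), 175--198.

\bibitem[De]{De} F.\ D\'eglise, \emph{Around the Gysin triangle II}, Doc.\ Math.\ \textbf{13} (2008),
613--675.

\bibitem[Gi]{Gi} P.\ Gille, \emph{Le probl\`eme de Kneser--Tits}, Ast\'erisque \textbf{326} (2009),
39--81.

\bibitem[GM]{GM} J.\ Greenlees and J.\ P.\ May, \emph{Generalized Tate cohomology}, Mem.\ Amer.\ Math.\
Soc.\ \textbf{113} (1995), no.\ 543.

\bibitem[GW]{GW} B.\ Guillou and C.\ Weibel, \emph{Operations in \'etale and motivic cohomology},
Trans.\ Amer.\ Math.\ Soc.\ \textbf{372} (2019), 1057--1090.

\bibitem[Ja]{Ja} J.\ C.\ Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer.\ Math.\
Soc., 2003.

\bibitem[Kah]{Kah} B.\ Kahn, \emph{Cohomological approaches to $\SK_1$ and $\SK_2$ of central simple
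algebras}, Doc.\ Math., Extra Volume Suslin (2010), 317--369.

\bibitem[Kar]{Kar} N.\ Karpenko, \emph{Grothendieck Chow motives of Severi--Brauer varieties},
St.\ Petersburg Math.\ J.\ \textbf{7} (1996), 649--661.

\bibitem[KMRT]{KMRT} M.-A.\ Knus, A.\ Merkurjev, M.\ Rost and J.-P.\ Tignol, \emph{The book of
involutions}, Amer.\ Math.\ Soc., 1998.

\bibitem[MVW]{MVW} C.\ Mazza, V.\ Voevodsky and C.\ Weibel, \emph{Lecture notes on motivic cohomology},
Amer.\ Math.\ Soc., 2006.

\bibitem[Me95]{Me95} A.\ Merkurjev, \emph{$K$-theory of simple algebras and algebraic groups}, Proc.\
Sympos.\ Pure Math.\ \textbf{58}, Part 1 (1995), 65--83.

\bibitem[Me99]{Me99} A.\ Merkurjev, \emph{Invariants of algebraic groups}, J.\ Reine Angew.\ Math.\
\textbf{508} (1999), 127--156.

\bibitem[MS]{MS} A.\ Merkurjev and A.\ Suslin, \emph{The group of $K_1$-zero-cycles on Severi--Brauer
varieties}, Nova J.\ Algebra Geom.\ \textbf{1} (1992), 297--315.

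\bibitem[PS]{PS} R.\ Parimala and V.\ Suresh, \emph{Period-index and $u$-invariant questions for
function fields over complete discretely valued fields}, Invent.\ Math.\ \textbf{197} (2014), 215--235.

\bibitem[Pl]{Pl} V.\ Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Math.\ USSR
Izv.\ \textbf{10} (1976), 211--243.

\bibitem[Pu]{Pu} O.\ Pushin, \emph{Higher Chern classes and Steenrod operations in motivic cohomology},
K-Theory \textbf{31} (2004), 307--321.

\bibitem[Ri]{Ri} J.\ Riou, \emph{Op\'erations de Steenrod motiviques}, arXiv:1207.3121.

\bibitem[Sa]{Sa} D.\ Saltman, \emph{Division algebras over $p$-adic curves}, J.\ Ramanujan Math.\ Soc.\
\textbf{12} (1997), 25--47; correction, \textbf{13} (1998), 125--129.

\bibitem[Su91]{Su91} A.\ Suslin, \emph{$\SK_1$ of division algebras and Galois cohomology}, Adv.\ Soviet
Math.\ \textbf{4} (1991), 75--99.

\bibitem[Su06]{Su06} A.\ Suslin, \emph{$\SK_1$ of division algebras and Galois cohomology revisited},
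Amer.\ Math.\ Soc.\ Transl.\ Ser.\ 2, \textbf{219} (2006), 125--147.

\bibitem[Th]{Th} M.\ Thakur, \emph{Albert algebras and the Tits--Weiss conjecture}, arXiv:1911.04976.

\bibitem[V03a]{V03a} V.\ Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ.\ Math.\
IH\'ES \textbf{98} (2003), 1--57.

\bibitem[V03b]{V03b} V.\ Voevodsky, \emph{Motivic cohomology with $\mathbf{Z}/2$-coefficients}, Publ.\
Math.\ IH\'ES \textbf{98} (2003), 59--104.

\bibitem[V11]{V11} V.\ Voevodsky, \emph{On motivic cohomology with $\mathbf{Z}/l$-coefficients}, Ann.\ of
Math.\ \textbf{174} (2011), 401--438.

\bibitem[Vos]{Vos} V.\ Voskresenskii, \emph{Algebraic groups and their birational invariants}, Amer.\
Math.\ Soc., 1998.

\bibitem[Wa]{Wa} S.\ Wang, \emph{On the commutator group of a simple algebra}, Amer.\ J.\ Math.\
\textbf{72} (1950), 323--334.

\bibitem[Wi]{Wi} B.\ Williams, \emph{The motivic cohomology of Stiefel varieties}, J.\ K-Theory
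\textbf{10} (2012), 141--163.

\bibitem[Wo]{Wo} T.\ Wouters, \emph{Comparing invariants of $\SK_1$}, arXiv:1003.1654.

\end{thebibliography}

\end{document}
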